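\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{claim}{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{rmk}{Remark}
\newcommand{\Mod}{\operatorname{Mod}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PSL}{\mathrm{PSL}_2(\Z)}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cW}{\mathcal W}
\newcommand{\cA}{\mathcal A}
\newcommand{\cR}{\mathcal R}
\newcommand{\sL}{\mathsf L}
\newcommand{\sR}{\mathsf R}

\begin{document}

\title{Recognizing normal all pseudo-Anosov subgroups is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For closed surfaces of infinitely many genera, we prove that no algorithm decides whether the normal closure of one pseudo-Anosov mapping class is all pseudo-Anosov. This holds even when the only alternative is that the normal closure is the whole mapping class group. In every genus at least 29, no algorithm decides whether a pseudo-Anosov class is a normal generator. In every large genus, killing one suitable pseudo-Anosov class gives a quotient that contains all finitely presented groups. The proofs use a new Dehn filling theorem for subsurfaces.
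\end{abstract}

\maketitle

\section{Introduction}

Call a subgroup of a mapping class group \emph{all pseudo-Anosov} if each of its nontrivial elements is pseudo-Anosov. Penner, Long and McCarthy asked whether a nontrivial normal subgroup can have this property \cite{Lo}. Whittlesey \cite{Wh} gave the first examples, in genus two and on punctured spheres. Dahmani, Guirardel and Osin \cite{DGO} gave examples in every genus: the normal closure of a suitable power of any pseudo-Anosov class will do. Maher and Tiozzo \cite{MT} extended this method to random classes, with no power taken. At the other extreme, Long \cite{Lo} found pseudo-Anosov classes that normally generate the whole group. Lanier and Margalit \cite{LM} proved that in genus at least three every pseudo-Anosov class of stretch factor at most $\sqrt2$ does so.

One would like a criterion that tells these two kinds of behavior apart. We show that there is no effective one. Write $\Mod(S_g)$ for the mapping class group of the closed orientable surface of genus $g$, and $\nc f$ for the normal closure of $f$. In each decision problem below the genus is fixed, and mapping classes are given as words in a finite generating set.

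\begin{thm}\label{A}
For infinitely many $g$, no algorithm decides, given a pseudo-Anosov $f\in\Mod(S_g)$, whether $\nc f$ is all pseudo-Anosov. This remains true if $\nc f$ is promised to be either all pseudo-Anosov or equal to $\Mod(S_g)$.
\end{thm}

\begin{thm}\label{B}
For every $g\ge29$, no algorithm decides whether a given pseudo-Anosov $f$ normally generates $\Mod(S_g)$. Likewise, none decides whether $\nc f$ has finite index.
\end{thm}

\begin{thm}\label{C}
For every $g\ge2$, no algorithm decides whether the normal closure of fourteen given pseudo-Anosov elements of $\Mod(S_g)$ is all pseudo-Anosov.
\end{thm}

A free group modulo one relator has solvable word problem, by a theorem of Magnus. A mapping class group modulo one relator can be as complicated as possible.

\begin{thm}\label{D}
For every sufficiently large $g$ there is a pseudo-Anosov $f$ such that $\Mod(S_g)/\nc f$ contains every finitely presented group. In particular, membership in $\nc f$ is undecidable. For infinitely many $g$, we can also take $\nc f$ to be all pseudo-Anosov.
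\end{thm}

The plan is to write presentations of Adian--Rabin type \cite{Ra} inside a free subgroup of the mapping class group, and then to merge all the relators into one. We merge them in two ways in section six, using either commuting involutions or disjoint subsurfaces. To control the second construction we prove the following in section four.

\begin{thm}\label{E}
For each $g\ge2$ there is a constant $D$ with this property. Let $Y\subset S_g$ be a connected essential subsurface, not an annulus or a pair of pants. Let $K\le\Mod(S_g)$ be supported in $Y$ and normalized by the stabilizer of $Y$. Suppose that every nontrivial element of $K$ moves every vertex of the curve graph of $Y$ a distance at least $D$. Then every element of $\nc K$ that is supported in $Y$ lies in $K$.
\end{thm}

The closest earlier results are those of Clay, Mangahas and Margalit \cite{CMM}, for subsurfaces whose translates overlap, and the composite rotating families of Dahmani \cite{Da}; see also \cite{DHS}. Dahmani's method allows disjoint translates. However, it works with a finite coloring of the subsurfaces that the rotations preserve, so the relators lie in a proper normal subgroup of finite index. That restriction would defeat the proof of Theorem \ref{B}. Our argument uses the windmills of \cite{DGO,Da}, axioms modeled on \cite{BBF}, and a ping-pong argument like that of \cite{CLM}, but it needs no coloring.

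\section{Background and definitions}

We refer to \cite{FM} for standard facts. The Dehn twist about a curve $c$ is $T_c$, geometric intersection number is $i(\cdot,\cdot)$, and $[u,v]=uvu^{-1}v^{-1}$. The word problem in $\Mod(S_g)$ is solvable, and one can decide whether a given class is pseudo-Anosov \cite{BH}.

\begin{lemma}[see \cite{LM}]\label{one}
If $g\ge3$ and $i(c,d)=1$, then $T_cT_d^{-1}$ normally generates $\Mod(S_g)$. Hence so does any $m$ for which there is a curve $d$ with $i(d,m(d))=1$.
\end{lemma}

Subsurfaces will be connected and essential, and will not be annuli or pairs of pants. The curve graph $C(Y)$ of a subsurface $Y$ is Gromov hyperbolic, and pseudo-Anosov classes of $Y$ act on it loxodromically \cite{MM1}. For a one-holed torus it is the Farey graph. We identify $C(Y)$ with its vertex set. The action of $\Mod(S_g)$ on $C(S_g)$ is acylindrical \cite{Bo}, as is that of $\PSL$ on the Farey graph.

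A multicurve \emph{cuts} $Y$ if it cannot be isotoped off $Y$. Two subsurfaces \emph{overlap} if the boundary of each cuts the other. A complete marking, or a multicurve that cuts $Y$, has a projection $\pi_Y(\cdot)\subset C(Y)$. For a marking this is the projection of its base. We put $d_Y(x,x')=\diam(\pi_Y(x)\cup\pi_Y(x'))$. The markings are the vertices of a connected graph.

\begin{thm}[Masur--Minsky \cite{MM2}, Behrstock \cite{Be}]\label{mm}
There is a constant $\theta=\theta(g)>0$ such that:
\begin{enumerate}
\item[(i)] all projections have diameter at most $\theta$, and $d_Y(x,x')\le\theta$ for adjacent markings $x,x'$;
\item[(ii)] if $Y$ and $Z$ overlap, then $\min\{d_Y(x,\partial Z),d_Z(x,\partial Y)\}\le\theta$ for every marking $x$;
\item[(iii)] given a marking $x$ and a multicurve $\gamma$, only finitely many subsurfaces $Y$ cut by $\gamma$ have $d_Y(x,\gamma)>\theta$.
\end{enumerate}
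\end{thm}

Next we recall Thurston's construction \cite{Th}. Two multicurves $\alpha,\beta$ that fill $S_g$ determine a singular flat structure with one unit square for each intersection point. The components of $\alpha$ and $\beta$ are the cores of the horizontal and vertical cylinders.

\begin{defn}
The filling pair $(\alpha,\beta)$ is \emph{good} if every component of either multicurve meets the other multicurve in the same number $n$ of points, and the holonomy vectors of the saddle connections generate $\Z^2$.
\end{defn}

For $g\ge3$ there are two curves that meet $2g-1$ times and have a single disk as complement \cite{AH}. Every side of a square is then a saddle connection, so the pair is good. For $g=2$ there are two filling curves that meet four times \cite{AH}. Their complement consists of two polygons with sixteen sides in all. Hence some side of a square is a saddle connection. Together with a saddle connection crossing the cylinder parallel to it, this side generates $\Z^2$. Thus every $S_g$ with $g\ge2$ has a good pair of single curves.

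We will treat two cases at once.
\begin{itemize}
\item In the \emph{closed case}, $\Sigma=S_g$ and $(\alpha,\beta)$ is a good pair.
\item In the \emph{torus case}, $\Sigma$ is a one-holed torus, $\alpha$ and $\beta$ are curves meeting once, and $n=1$. Mapping classes fix the boundary pointwise.
\end{itemize}
In the closed case let $V\le\Mod(\Sigma)$ be the affine group of the flat structure. It is the stabilizer of the associated Teichm\"uller disk. Since the pair is good, the derivative maps $V$ into $\PSL$, with finite kernel $V_0$. In the torus case let $V=\Mod(\Sigma)$, let $V\to\PSL$ be the action on homology, and let $V_0$ be the kernel, which is the center. In both cases we write this homomorphism as $v\mapsto\bar v$.

Let $a=T_\alpha$ and $b=T_\beta^{-1}$, where we twist once about each component. The group $V_0$ preserves $\alpha$ and $\beta$, so it commutes with $a$ and $b$. With suitable sign conventions,
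\[
\bar a=\sR^n,\qquad \bar b=\sL^n,\qquad\text{where }\ 
\sR=\begin{pmatrix}1&1\\0&1\end{pmatrix},\quad
\sL=\begin{pmatrix}1&0\\1&1\end{pmatrix}.
\]

\begin{defn}
Put $s=ab^2$, $t=b^2a^{10}b^{23}a^2$, $H=\langle s,t\rangle$ and $M=HV_0$.
\end{defn}

Modulo $s$ we have $a=b^{-2}$ and $t=b$. Therefore \emph{$H$ normally generates $\langle a,b\rangle$}. Note also that every normal subgroup of $H$ is normal in $M$.

\section{Preliminary lemmas}

\begin{lemma}\label{mal}
The group $\bar H$ is free on $\bar s,\bar t$, and its nontrivial elements are hyperbolic. If $u\in\PSL$ and $\bar H\cap u\bar Hu^{-1}\ne1$, then $u\in\bar H$.
\end{lemma}

\begin{proof}
The group $\PSL$ acts simply transitively on the oriented edges of the planar trivalent tree, and it preserves left and right turns. There is an oriented edge $e$ such that, for each positive word $w$ in $\sL,\sR$, the path from $e$ to $we$ has turn sequence $w$. We have
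\[
\bar s=\sR^n\sL^{2n},\qquad \bar t=\sL^{2n}\sR^{10n}\sL^{23n}\sR^{2n}.
\]
Close up the two corresponding paths, and glue the resulting circuits along $e$. This gives a theta graph with edges $e$, $I_s$ and $I_t$. The two words have different first letters and different last letters. So the universal cover of the theta graph embeds in the tree, as a subtree $\mathcal T$ on which $\bar H$ acts as the deck group. In particular $\bar H$ is free on $\bar s,\bar t$.

Consider the maximal runs of equal turns along an oriented line in $\mathcal T$. A forward passage through $I_t$ contains the maximal runs $\sR^{10n}$ and $\sL^{23n}$. A backward passage contains $\sR^{23n}$ and $\sL^{10n}$. Any other run has at most $2n$ turns along the circuit $e\cup I_s$, and at most $2n$ further turns at each end. So it has length at most $6n$. Since runs are bounded, $\bar H$ has no parabolic elements.

Suppose $\bar H\cap u\bar Hu^{-1}\ne1$. Then $u$ carries an oriented line of $\mathcal T$ to another. If one of these lines crosses a lift of $I_t$, it has a run $\sL^{23n}$ or $\sR^{23n}$, and this run determines its own position and direction in the theta graph. Otherwise both lines wind around $e\cup I_s$. The turn sequence is then periodic with period $\sR^n\sL^{2n}$ or $\sR^{2n}\sL^n$, according to the direction, and again it determines position and direction. In either case $u$ agrees with an element of $\bar H$ on an oriented edge. So $u\in\bar H$.
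\end{proof}

It follows that $H$ is free on $s,t$, and that its nontrivial elements are pseudo-Anosov on $\Sigma$. Fix a curve $v\in C(\Sigma)$. The group $H$ acts on a Teichm\"uller disk as a convex cocompact Fuchsian group, so its orbits in Teichm\"uller space are quasiconvex. Hence $h\mapsto hv$ is a quasi-isometric embedding of $H$ in $C(\Sigma)$ \cite{KL}. (In the torus case this is the familiar fact about bounded continued fractions.) Thus $\Lambda=Mv$ is quasiconvex in $C(\Sigma)$.

\begin{lemma}\label{sep}
For each $r$ there is a bound, uniform in $u\in\Mod(\Sigma)\setminus M$, on the length of a geodesic that lies within distance $r$ of both $\Lambda$ and $u\Lambda$.
\end{lemma}

\begin{proof}
This is a standard use of acylindricity. In the torus case we work modulo the center. After increasing $r$, we may replace $\Lambda$ by $Hv$. Choose $R$ so that only boundedly many elements move each of two given points at distance at least $R$ by at most $4r$.

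For a vertex $z$ of the geodesic, choose $h_z,h'_z\in H$ with $h_zv$ and $uh'_zv$ within $r$ of $z$. Put $u_z=h_z^{-1}uh'_z$. Suppose that the geodesic continues to a vertex $y$ at distance $R+2r$ from $z$. Then $u_z$ moves $v$ by at most $2r$, and it carries $p=(h'_z)^{-1}h'_yv$ to within $2r$ of $q=h_z^{-1}h_yv$. The points $p,q\in Hv$ lie at distance between $R$ and $R+4r$ from $v$. So there are boundedly many possibilities for $(p,q)$, and hence for $u_z$.

If the geodesic is long enough, then $u_z=u_{z'}$ for two vertices more than $2r$ apart. In that case $h_{z'}h_z^{-1}$ is a nontrivial element of $H\cap uHu^{-1}$. In the closed case, the axis of this element lies in our Teichm\"uller disk and in its image under $u$. A Teichm\"uller geodesic lies in only one such disk, so $u\in V$. In both cases Lemma \ref{mal} now gives $\bar u\in\bar H$, that is, $u\in M$.
\end{proof}

The next lemma is a version of the Adian--Rabin construction in which there are no short relations.

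\begin{lemma}\label{ar}
Let $U=\langle u_1,\dots,u_m\mid r_1,\dots,r_q\rangle$ be a group that is not free, and let $\ell>0$. From a word $w$ in the $u_i$ one can compute a list $\cR_w$ of $q+2$ nontrivial elements of $H$ whose normal closure $N_w$ in $H$ has these properties.
\begin{enumerate}
\item[(i)] If $w=1$ in $U$, then $N_w=H$.
\item[(ii)] If $w\ne1$ in $U$, then $U$ embeds in $H/N_w$, and $N_w$ has no nontrivial element of length at most $\ell$ in $s,t$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose disjoint sets $J_1,\dots,J_{m+2}$, each consisting of 100 multiples of ten greater than $\ell+1$. Taking products in increasing order, put
\[
W_i=\prod_{j\in J_i}s^jt^j\quad(i\le m),\qquad
W_i=\prod_{j\in J_i}s^jws^{-j}\,t^jwt^{-j}\quad(i>m).
\]
Let $Q_w$ be the quotient of $U*\langle s\rangle*\langle t\rangle$ by the relators
\[
u_i^{-1}W_i\ \ (i\le m),\qquad s^{-1}W_{m+1},\qquad W_{m+2}t^{-1}.
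\]
Eliminating the $u_i$ gives a presentation $Q_w=\langle s,t\mid\cR_w\rangle$ with $q+2$ relators. If $w=1$ in $U$, then $s=t=1$ in $Q_w$. This proves (i).

Suppose $w\ne1$. Each displayed relator has at least 200 syllables. Any four cyclically consecutive syllables include an adjacent pair made of a power of $s$ and a power of $t$. Such a pair occurs only once in the cyclic relators and their inverses. Hence pieces have at most five syllables, and the condition $C'(1/6)$ over the free product holds. By \cite[Theorem V.9.3]{LS}, a nontrivial element of the free product that dies in $Q_w$ contains more than half of a cyclic relator or of its inverse. This proves (ii).

In neither case are all the elements of $\cR_w$ trivial in $H$, because $U$ is not free. We replace any trivial ones by copies of a nontrivial one.
\end{proof}

\section{Groups generated by large rotations}

Let a group $G$ act on a connected graph with vertex set $X$, and on a set $\cY$. Suppose that each unordered pair of distinct elements of $\cY$ is declared either to \emph{overlap} or to be \emph{disjoint}. Suppose that each $Y\in\cY$ comes with
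\begin{itemize}
\item a metric space $C(Y)$,
\item a nonempty set $\pi_Y(x)\subset C(Y)$ for each $x\in X$,
\item a nonempty set $\pi_Y(Z)\subset C(Y)$ for each $Z$ that overlaps $Y$, and
\item a subgroup $K_Y$ of the stabilizer of $Y$.
\end{itemize}
We require all of this to be equivariant. Thus $G$ preserves overlapping, acts by isometries $g\colon C(Y)\to C(gY)$ that respect the projections, and satisfies $gK_Yg^{-1}=K_{gY}$. As before, $d_Y$ denotes the diameter of the union of two projections. We write $\dist$ for the infimal distance between two sets. We assume the following, for constants $\theta>0$ and $D\ge25\theta$.
\begin{enumerate}
\item[(P1)] All projections have diameter at most $\theta$, and $d_Y(x,x')\le\theta$ for adjacent $x,x'$.
\item[(P2)] If $Y$ and $Z$ overlap and $x\in X$, then $\min\{d_Y(x,Z),d_Z(x,Y)\}\le\theta$.
\item[(P3)] Given $x$ and $Y$, only finitely many $Z$ overlapping $Y$ have $d_Z(x,Y)>\theta$.
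\item[(P4)] If $Y$ and $Z$ are disjoint, then $K_Y$ commutes with $K_Z$, fixes $Z$, and acts trivially on $C(Z)$.
\item[(P5)] Every nontrivial element of $K_Y$ moves every point of $C(Y)$ at least $D$.
\end{enumerate}
For $\cW\subset\cY$, let $K_\cW$ be the group generated by the $K_Y$ with $Y\in\cW$.

\begin{defn}
A \emph{windmill} is a pair of $K_\cW$-invariant sets $W\subset X$ and $\cW\subset\cY$ such that $W$ is nonempty and $\diam\pi_Y(W)\le8\theta$ for every $Y\notin\cW$.
\end{defn}

\begin{thm}\label{wind}
If $(W,\cW)$ is a windmill and $g\in K_\cY\setminus K_\cW$, then some $Z\in\cY$ satisfies
\[
\dist\bigl(\pi_Z(W),\pi_Z(gW)\bigr)\ge D-12\theta .
\]
\end{thm}

\begin{proof}
We show how to enlarge a windmill. Let
\[
\cA=\{Y\notin\cW:\diam\pi_Y(W)>2\theta\}.
\]
This set is $K_\cW$-invariant, so $K_\cW$ normalizes $K_\cA$. Let $B_Y$ be the closed $2\theta$-neighborhood of $\pi_Y(W)$. For $Z\in\cA$ we have $\diam B_Z\le12\theta$, so (P5) gives
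\begin{equation}\label{far}
\dist(B_Z,kB_Z)\ge D-12\theta\ge13\theta\qquad(1\ne k\in K_Z).
\end{equation}
If $Z\in\cA$ overlaps $Y$, then $d_Z(x,Y)>\theta$ for some $x\in W$, since $\diam\pi_Z(W)>2\theta$. By (P2),
\begin{equation}\label{close}
d_Y(x,Z)\le\theta\quad\text{for some }x\in W.
\end{equation}
Call $Y\in\cY$ \emph{near} if $\dist(\pi_Z(Y),kB_Z)>\theta$ for every $Z\in\cA$ that overlaps $Y$ and every nontrivial $k\in K_Z$. Each $Y\in\cA$ is near. Indeed, \eqref{close} with the roles exchanged gives $\pi_Z(Y)\subset B_Z$, and then \eqref{far} applies.

A \emph{word} is a product $\gamma=k_1\cdots k_n$ with specified $Z_i\in\cA$ and $1\ne k_i\in K_{Z_i}$. It \emph{begins with} $Y$ if there is an $i$ such that $Z_i=Y$ and $Z_1,\dots,Z_{i-1}$ are disjoint from $Y$. It is \emph{reduced} if there is no $i$ for which $k_{i+1}\cdots k_n$ begins with $Z_i$. Subwords and inverses of reduced words are reduced. By (P4), a shortest word for an element of $K_\cA$ is reduced.

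\begin{claim}
If $Y$ is near and the reduced word $\gamma$ does not begin with $Y$, then $\pi_Y(\gamma W)\subset B_Y$.
\end{claim}

We induct on the length of $\gamma$, for all near $Y$ at once. The empty word is clear. Write $\gamma=k_1\gamma'$ and $Z=Z_1$, so that $Z\ne Y$. If $Z$ is disjoint from $Y$, then $\pi_Y(\gamma W)=\pi_Y(\gamma'W)$ and $\gamma'$ does not begin with $Y$. So we are done by induction.

Suppose $Z$ overlaps $Y$. Since $Z$ is near and $\gamma'$ does not begin with $Z$, induction gives $\pi_Z(\gamma W)\subset k_1B_Z$. As $Y$ is near, each $y\in\gamma W$ has $d_Z(y,Y)>\theta$. Hence $d_Y(y,Z)\le\theta$ by (P2). Now \eqref{close} gives $\pi_Y(y)\subset B_Y$, proving the claim.

In particular, a nonempty reduced word $\gamma$ has $\pi_{Z_1}(\gamma W)\subset k_1B_{Z_1}$. Therefore
\begin{equation}\label{move}
\dist\bigl(\pi_{Z_1}(W),\pi_{Z_1}(\gamma W)\bigr)\ge D-12\theta.
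\end{equation}

\begin{claim}
Every $Y\in\cY$ has a near translate under $K_\cA$.
\end{claim}

Suppose not, and put $Y_0=Y$. For $j=1,2,\dots$ choose $Z_j\in\cA$ overlapping $Y_{j-1}$, and $1\ne k_j\in K_{Z_j}$, such that
\[
\dist(\pi_{Z_j}(Y_{j-1}),k_jB_{Z_j})\le\theta .
\]
Put $Y_j=k_j^{-1}Y_{j-1}$ and $\gamma_j=k_1\cdots k_j$.

Each $\gamma_j$ is reduced. Otherwise $Z_i=Z_l=Z$ for some $i<l$, with all of $Z_{i+1},\dots,Z_{l-1}$ disjoint from $Z$. By (P4), $\pi_Z(Y_i)=\pi_Z(Y_{l-1})$. This set has diameter at most $\theta$ and comes within $\theta$ of both $B_Z$ and $k_lB_Z$, contrary to \eqref{far}.

Fix $x\in W$ and let $Z'_j=\gamma_{j-1}Z_j$, which overlaps $Y$. The word $\gamma_{j-1}^{-1}$ does not begin with $Z_j$. By Claim 1, both $\pi_{Z'_j}(x)$ and $\pi_{Z'_j}(\gamma_{j-1}x)$ lie in $\gamma_{j-1}B_{Z_j}$. On the other hand, $\pi_{Z'_j}(Y)$ comes within $\theta$ of $\gamma_jB_{Z_j}$. Thus
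\[
d_{Z'_j}(x,Y)\ge12\theta\qquad\text{and}\qquad d_{Z'_j}(x,\gamma_{j-1}x)\le12\theta.
\]
For $i<j$, Claim 1 applied to $k_{i+1}\cdots k_{j-1}$ gives $\pi_{Z'_i}(\gamma_{j-1}x)\subset\gamma_iB_{Z_i}$. So $d_{Z'_i}(x,\gamma_{j-1}x)\ge13\theta$, and $Z'_i\ne Z'_j$. The infinitely many $Z'_j$ now contradict (P3). This proves the claim.

Let $\cW'=K_\cA(\cW\cup\cA)$, and let $W'$ be the $1$-neighborhood of $K_\cA W$ in $X$. Both sets are invariant under $K_{\cW'}=K_\cA K_\cW$. Suppose $Y\notin\cW'$. To bound $\diam\pi_Y(W')$ we may assume, by Claim 2, that $Y$ is near. Since $Y\notin\cW\cup\cA$, we have $\diam\pi_Y(W)\le2\theta$, and no word begins with $Y$. Claim 1 gives $\diam\pi_Y(K_\cA W)\le6\theta$, and then (P1) gives $\diam\pi_Y(W')\le8\theta$. So $(W',\cW')$ is a windmill.

Iterating gives increasing windmills $(W_j,\cW_j)$, starting with $(W,\cW)$, such that the $W_j$ exhaust $X$. If $K_Y\ne1$, then (P5) gives $\diam\pi_Y(W_j)\ge D$ for large $j$, and so $Y\in\cW_j$. Hence the groups $K_{\cW_j}$ exhaust $K_\cY$. Choose $j$ with $g\in K_{\cW_{j+1}}\setminus K_{\cW_j}$. Then $gW_j=\gamma W_j$ for a nonempty reduced word $\gamma$ at stage $j$. Since $W\subset W_j$, inequality \eqref{move} finishes the proof.
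\end{proof}

\begin{proof}[Proof of Theorem \ref{E}]
Let $X$ be the set of markings, let $\cY$ be the orbit of $Y$, and put $K_{uY}=uKu^{-1}$. Distinct translates of $Y$ have the same complexity, so neither is nested in the other. They therefore overlap or are disjoint. Put $\pi_Z(Z')=\pi_Z(\partial Z')$. Theorem \ref{mm} gives (P1)--(P3), and (P4) is clear. With $D=25\theta$, the hypothesis is (P5).

Choose a marking $x$ whose base contains $\partial Y$. Let $W$ be its orbit under the group of classes supported in $Y$. If $Z$ overlaps $Y$, then the projection to $Z$ of each marking in $W$ contains $\pi_Z(\partial Y)$. If $Z$ is disjoint from $Y$, then $\pi_Z$ is constant on $W$. So $(W,\{Y\})$ is a windmill. An element of $\nc K$ supported in $Y$ preserves $W$, and so lies in $K$ by Theorem \ref{wind}.
\end{proof}

\section{Deep normal subgroups of $H$ have all pseudo-Anosov normal closure}

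We return to the two cases of section two. The next lemma is an instance of the Dehn filling theory of \cite{DGO}. We deduce the form we need from Theorem \ref{wind}.

\begin{lemma}\label{deep}
For each $D_0$ there is an $\ell$ with the following property. Let $N$ be a normal subgroup of $H$ with no nontrivial element of length at most $\ell$, and let $K$ be its normal closure in $\Mod(\Sigma)$. Then $K\cap H=N$, and every nontrivial element of $K$ moves every vertex of $C(\Sigma)$ at least $D_0$. In the closed case, $K$ is all pseudo-Anosov provided $D_0$ is large enough.
\end{lemma}

\begin{proof}
Take $X=C(\Sigma)$ and $\cY=\Mod(\Sigma)/M$, and let any two distinct cosets overlap. For $Y=uM$ put $C(Y)=u\Lambda$, with the metric induced from $X$, and put $K_Y=uNu^{-1}$. Let $\pi_Y(x)$ be the set of points of $u\Lambda$ nearest to $x$, and let $\pi_Y(Z)=\pi_Y(C(Z))$.

Nearest point projection to a quasiconvex set in a hyperbolic graph is coarsely Lipschitz. Moreover, if two points have distant projections, then a geodesic joining them has a long segment near the set. Together with Lemma \ref{sep}, this gives (P1).

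If $d_Y(x,Z)$ is large, then a geodesic from $x$ to $\pi_Z(x)$ passes near $C(Y)$. So $\pi_Z(x)$ is close to $\pi_Z(Y)$, which is (P2). For (P3), fix a geodesic from $x$ to $C(Y)$. Each $Z$ with $d_Z(x,Y)$ large has a long segment of this geodesic near $C(Z)$. There are finitely many segments, and by Lemma \ref{sep} each serves at most one $Z$.

The resulting constant $\theta$ does not depend on $N$. Axiom (P4) is vacuous. Finally, $N$ is normal in $M$ and $H$ is quasi-isometrically embedded, so (P5) holds for any prescribed $D$ once $\ell$ is large.

Apply Theorem \ref{wind} to the windmill $(\Lambda,\{M\})$. Since $H$ preserves $\Lambda$, we get $K\cap H=N$. Next apply it to $(\{x\},\emptyset)$ for an arbitrary curve $x$. By (P1), each nontrivial element of $K$ moves $x$ at least $D/\theta-12$, which we may take to exceed $D_0$.

In the closed case, a reducible class moves some curve a distance at most one. There are only finitely many conjugacy classes of periodic elements, so each periodic class moves some curve a uniformly bounded distance. The last assertion follows from Thurston's classification.
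\end{proof}

\section{Replacing many relators by one}

We first use commuting involutions. The way a twist is expressed below comes from the usual lantern proof that mapping class groups are perfect \cite{FM}.

\begin{lemma}\label{inv}
Let $k\ge1$ and $p=25k$, and let $g=2^p(h-1)+1$ with $h\ge p+3$. There is a good pair on $S_g$ with the following property. From any list $\cR$ of $k$ elements of $\langle a,b\rangle$ one can compute an element $f\in\nc\cR\le\Mod(S_g)$ such that
\begin{enumerate}
\item[(i)] $\nc f$ contains $[r,a]$ and $[r,b]$ for every $r\in\cR$;
\item[(ii)] if $\cR$ normally generates $\langle a,b\rangle$, then $\nc f=\Mod(S_g)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $E=(\Z/2)^p$, with basis $\tau_1,\dots,\tau_p$. Take a standard basis of $H_1(S_h)$, with two elements for each handle. Send the first element of the $i$th handle to $\tau_i$ for $i\le p$, and send the rest to the identity. This defines an unbranched cover $S_g\to S_h$ with deck group $E$. Let $E_i$ be generated by the $\tau_j$ with $j\ne i$. Lifting a homeomorphism that exchanges two handles gives $\phi_i\in\Mod(S_g)$ with
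\[
\phi_i\tau_1\phi_i^{-1}=\tau_i,\qquad \phi_iE_1\phi_i^{-1}=E_i .
\]

Let $S'=S_g/E_1$, and let $\sigma$ be the deck involution of $S'\to S_h$. The cover $S_g\to S'$ is given by a homomorphism $\xi\colon H_1(S';\Z/2)\to E_1$. Let $\mathcal L\le\Mod(S')$ be the group of classes that preserve $\xi$. It contains $\sigma$ and the level two subgroup. The lifts of elements of $\mathcal L$ form a subgroup $\widetilde{\mathcal L}\le\Mod(S_g)$ that commutes with $E_1$. Two lifts of one class differ by an element of $E_1$, and $\tau_1$ is a lift of $\sigma$.

The last three handles of $S_h$ lift to disjoint subsurfaces $P$ and $\sigma P$ of $S'$, each of genus three with one boundary component. The cover $S_g\to S'$ is trivial over them. In particular $\Mod(P)\le\mathcal L$. Choose curves $c,c'\subset P$ that meet once.

Now $T_cT_{\sigma c}^{-1}=[T_c,\sigma]$ is a product of two $\mathcal L$-conjugates of $\sigma$. Conjugating by $\Mod(P)$ shows that the same holds for $T_dT_{\sigma c}^{-1}$, whenever $d\subset P$ is nonseparating. So for two such curves $d,d'$, the element $T_dT_{d'}^{-1}$ is a product of four conjugates. A lantern relation in $P$ with all seven curves nonseparating writes a twist as a product of three such elements. Thus each of $T_c$ and $T_{c'}$ is a product of twelve $\mathcal L$-conjugates of $\sigma$.

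Take two curves $\alpha',\beta'$ on $S'$ whose complement is a disk, as in section two. They meet an odd number of times. After applying a mapping class, we may assume that their mod two homology classes are those of $c$ and $c'$. The level two subgroup is transitive on the nonseparating curves in a given mod two class. So $\alpha'=\psi(c)$ and $\beta'=\psi'(c')$ with $\psi,\psi'\in\mathcal L$.

Let $\alpha,\beta$ be the preimages of $\alpha',\beta'$ in $S_g$. Each component maps with degree one, and every vertex of the square tiling is singular. So the pair is good. The elements $a,b\in\widetilde{\mathcal L}$ are lifts of $T_{\alpha'}$ and $T_{\beta'}^{-1}$. Hence there are $v_1,\dots,v_{24}\in\widetilde{\mathcal L}$ such that
\[
a,b\in\langle E_1,\ v_1\tau_1v_1^{-1},\dots,v_{24}\tau_1v_{24}^{-1}\rangle .
\]

Let $v_{25}$ be a lift of $\psi$. The commutator $m=[a,v_{25}\tau_1v_{25}^{-1}]$ is conjugate to the multitwist with exponent $1$ on each lift of $c$ and $-1$ on each lift of $\sigma c$. A lift of $c'$ meets the union of these curves exactly once, so it meets its image under the multitwist once. By Lemma \ref{one}, $m$ normally generates $\Mod(S_g)$. None of the choices so far depends on $\cR$.

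List the $25k$ elements $v_j^{-1}rv_j$, for $r\in\cR$ and $j\le25$, as $y_1,\dots,y_p$. Define
\[
f_i=\phi_iy_i\phi_i^{-1},\qquad f=f_1f_2\cdots f_p\in\nc\cR .
\]
Each $f_j$ commutes with $E_j$. So $\tau_i$ commutes with $f_j$ whenever $j\ne i$. In $\Mod(S_g)/\nc f$, the element $f_i$ is a word in the other $f_j$, and so it also commutes with $\tau_i$. It follows that, in this quotient, every $r\in\cR$ commutes with all the $v_j\tau_1v_j^{-1}$. Since $r$ commutes with $E_1$, we obtain (i).

Suppose that $\cR$ normally generates $\langle a,b\rangle$. By (i), the image of $\cR$ in the quotient then generates the image of $\langle a,b\rangle$. So the image of $a$ commutes with that of $v_{25}\tau_1v_{25}^{-1}$. Thus $m\in\nc f$, and (ii) follows.
\end{proof}

The second construction gives up control of the reducible elements, but it works in every large genus. Here we are in the torus case. We embed the one-holed torus $\Sigma$ in $S_g$, and regard $\Mod(\Sigma)=\langle a,b\rangle$ as a subgroup of $\Mod(S_g)$.

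\begin{lemma}\label{tori}
Let $k\ge1$ and $g\ge2k+1$. From any list $\cR$ of $k$ pseudo-Anosov elements of $\Mod(\Sigma)$ one can compute a pseudo-Anosov element $f\in\nc\cR\le\Mod(S_g)$ that satisfies (i) and (ii) of Lemma \ref{inv}.
\end{lemma}

\begin{proof}
Write $\cR=(r_1,\dots,r_k)$. Choose $\phi_0,\dots,\phi_{2k}\in\Mod(S_g)$ so that the tori $\phi_i\Sigma$ are disjoint. For $1\le i\le2k$ put $h_i=\phi_ir_{\lceil i/2\rceil}\phi_i^{-1}$. Let $c_i=\phi_i\alpha$ for odd $i$, and $c_i=\phi_i\beta$ for even $i$. Put $h=h_1\cdots h_{2k}$.

Let $Z$ be the complement of a regular neighborhood of $c_1\cup\dots\cup c_{2k}$. It is connected and contains $\phi_0\Sigma$. Let $J$ be the normal closure of $\phi_0r_1\phi_0^{-1}$ in the group of classes supported in $Z$.

For any $u\in J$, the element $f=hu$ lies in $\nc\cR$. The twist $T_{c_i}$ commutes with $u$ and with each $h_j$ for $j\ne i$. So $[f,T_{c_i}]=[h_i,T_{c_i}]$, which gives (i). If $\cR$ normally generates $\Mod(\Sigma)$, then by (i) this group has abelian image modulo $\nc f$. In that case $T_\alpha T_\beta^{-1}\in\nc f$, and Lemma \ref{one} gives (ii).

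It remains to show that $hu$ is pseudo-Anosov for some $u\in J$. We can then find one by enumerating $J$ and testing each product. An infinite normal subgroup of the pure mapping class group of the interior of $Z$ contains a pseudo-Anosov element \cite{Iv}. So some $u_0\in J$ is pseudo-Anosov on $Z$.

Put $f=hu_0^e$ and $Z_j=f^jZ$. Since $h^{\pm1}(c_i)$ crosses $c_i$, consecutive $Z_j$ overlap and have no boundary curve in common. We have $Z_1=hZ$ and $Z_{-1}=u_0^{-e}h^{-1}Z$. Hence, for large $e$,
\[
d_{Z_j}(\partial Z_{j-1},\partial Z_{j+1})>4\theta\quad\text{for all }j,
\]
where $\theta$ comes from Theorem \ref{mm}.

Say that a marking $x$ is \emph{before} $Z_j$ if $d_{Z_j}(x,\partial Z_{j-1})\le\theta$, and \emph{after} $Z_j$ if $d_{Z_j}(x,\partial Z_{j+1})\le\theta$. It cannot be both. By Theorem \ref{mm}(ii), it is after $Z_j$ or before $Z_{j+1}$. Choose $x$ that is neither before nor after $Z_0$. By induction, $x$ is before $Z_j$ for $j>0$ and after $Z_j$ for $j<0$. Consequently, for $i<l$,
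\[
d_{Z_j}(f^ix,f^lx)>2\theta\ \text{ if }i<j<l,\qquad
d_{Z_j}(f^ix,f^lx)\le2\theta\ \text{ if }j<i\text{ or }j>l .
\]
In particular, the $Z_j$ are all distinct.

Suppose that $f^q$ fixes a curve $\gamma$, where $q>0$. The only curves that do not cut $Z$ are the $c_i$. So $\gamma$ cuts $Z_j$ for $j=0$ or $j=1$, and then it cuts every $Z_{j+lq}$. By Theorem \ref{mm}(iii),
\[
d_{Z_j}(\gamma,f^{-lq}x)=d_{Z_{j+lq}}(\gamma,x)\le\theta
\]
when $|l|$ is large. This gives $d_{Z_j}(f^{-lq}x,f^{lq}x)\le2\theta$ for large $l$, a contradiction. So $f$ is pseudo-Anosov.
\end{proof}

\section{Undecidability}

Borisov \cite{Bor} constructed a finitely presented group $U$ with twelve relators and unsolvable word problem. We use this group in the next three proofs, so the lists $\cR_w$ of Lemma \ref{ar} have fourteen entries. In each proof $\ell$ is a fixed integer that does not depend on $w$.

\begin{proof}[Proof of Theorem \ref{C}]
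Take a good pair of single curves on $S_g$. Choose $\ell$ so that Lemma \ref{deep} gives an all pseudo-Anosov subgroup. If $w\ne1$ in $U$, then $\nc{\cR_w}$ is all pseudo-Anosov. If $w=1$, then $\nc{\cR_w}$ contains $H$, and hence contains the Dehn twist $a$. An algorithm as in the theorem would therefore solve the word problem of $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Let $g=2^{350}(h-1)+1$ with $h\ge353$. Take the good pair of Lemma \ref{inv} for $k=14$, and choose $\ell$ as in the last proof. Let $f_w$ be the element computed from $\cR_w$. If $w=1$, then $\cR_w$ normally generates $\langle a,b\rangle$, so $\nc{f_w}=\Mod(S_g)$. If $w\ne1$, then $\nc{f_w}\le\nc{\cR_w}$ is all pseudo-Anosov.

Suppose that an algorithm as in the theorem exists. Given $w$, test whether $f_w$ is pseudo-Anosov. If it is, the algorithm determines whether $w=1$. If it is not, then $w=1$ exactly when $f_w\ne1$, and this can also be decided. So $U$ has solvable word problem, a contradiction.
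\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Work in the torus case. Choose $\ell$ from Lemma \ref{deep}, with $D_0$ equal to the constant of Theorem \ref{E}. Since $g\ge2\cdot14+1$, Lemma \ref{tori} computes a pseudo-Anosov $f_w$ from $\cR_w$. If $w=1$, then $\nc{f_w}=\Mod(S_g)$.

Suppose $w\ne1$, and let $K$ be the normal closure of $\cR_w$ in $\Mod(\Sigma)$. The stabilizer of $\Sigma$ acts on $\Mod(\Sigma)$ by inner automorphisms, so it normalizes $K$. Theorem \ref{E} and Lemma \ref{deep} give
\[
\nc{f_w}\cap H\ \le\ \nc K\cap H=K\cap H=N_w .
\]
The group $H/N_w$ contains $U$, and so is infinite. Hence $\nc{f_w}$ has infinite index. Either algorithm in the theorem would thus solve the word problem of $U$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{D}]
This time let $U$ be a finitely presented acyclic group that contains every finitely presented group \cite{BDM}. Fix a word $w$ that is nontrivial in $U$. For large $g$, form $f=f_w$ as in the proof of Theorem \ref{B}. For the genera allowed by Lemma \ref{inv}, we may instead form $f$ as in the proof of Theorem \ref{A}, and then $\nc f$ is all pseudo-Anosov. In both constructions $\nc f\cap H\le N_w$.

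Let $\widehat H$ be the image of $H$ in $\Mod(S_g)/\nc f$. By property (i) in Lemmas \ref{inv} and \ref{tori}, the image of $\cR_w$ is central in $\widehat H$. So $\widehat H$ is a central extension of $H/N_w$, which contains $U$. A central extension of an acyclic group splits. Therefore $U$ embeds in $\widehat H$.

In particular, the quotient has unsolvable word problem. It follows that $f\ne1$, so $f$ is pseudo-Anosov in both constructions.
\end{proof}

\begin{rmk}
For a single mapping class our results fall short of covering every genus. Theorem \ref{A} needs a large elementary abelian group of symmetries, and Theorem \ref{B} needs 29 handles. We do not know whether the corresponding problems are decidable in genus two or three.
\end{rmk}

\end{document}
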